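# Hyperbolic manifolds have negative jet curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Demailly's conjecture that a compact directed manifold is Kobayashi hyperbolic if and only if it has nondegenerate negative $k$-jet curvature for large $k$. We deduce it from a converse to the Ahlfors–Schwarz lemma, with the sharp constant, on compact subsets of an arbitrary complex manifold. This gives curvature characterizations of Borel hyperbolicity for projective varieties, of hyperbolic embeddings, and of the Kobayashi–Royden metric.

## 1. Introduction

Javanpeykar and Kucharczyk [JK] call a variety *Borel hyperbolic* if every holomorphic map to it from a reduced variety is algebraic. For proper varieties this is equivalent to Brody and Kobayashi hyperbolicity. In Borel's original examples, the reason for all these properties is negative curvature. We show that curvature accounts for the hyperbolicity of every compact manifold, provided it is measured on jets.

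### Definitions

We follow Demailly [De, §§5–7]. A *directed manifold* $(X,V)$ is a complex manifold with a nonzero holomorphic subbundle $V\subset T_X$. A *$V$-curve* is a holomorphic curve tangent to $V$. A compact $(X,V)$ is *hyperbolic* if every $V$-curve $\mathbb C\to X$ is constant.

The Semple tower is defined by $(X_0(V),V_0)=(X,V)$ and $X_{k+1}(V)=\mathbb P(V_k)$. Here $V_{k+1}$ is the preimage of the tautological line $\mathcal O(-1)$ under the differential of the projection. A nonconstant $V$-curve $f$ has lifts $f_{[k]}$ to $X_k(V)$, and $f'_{[k-1]}$ is a section of $f_{[k]}^*\mathcal O(-1)$. The lifts of immersed curves fill a dense open set $X_k(V)^{\rm reg}$, the space of immersed $k$-jets modulo reparametrization.

A *$k$-jet metric* $H$ is a singular Hermitian metric on $\mathcal O_{X_k(V)}(-1)$ whose local weights are quasi-plurisubharmonic. We call it *regular* if it is smooth and positive on $X_k(V)^{\rm reg}$. For a curve with parameter $t$, write
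$$H(f)=|f'_{[k-1]}|_H^2,\qquad \partial=\partial/\partial t,\qquad \Delta=\partial\bar\partial .$$
The Poincaré metric $\Pi=(1-|t|^2)^{-2}$ of the disc $\mathbb D$ satisfies $\Delta\log\Pi=2\Pi$.

The pair $(X,V)$ has *nondegenerate negative $k$-jet curvature* if there is a $k$-jet metric, with weights locally bounded on $X_k(V)^{\rm reg}$, whose curvature current is negative definite along $V_k$.

### Results

**Theorem A** (Demailly's conjecture [De, §7]). *A compact directed manifold is hyperbolic if and only if it has nondegenerate negative $k$-jet curvature for all large $k$.*

No projectivity, Kähler or integrability assumption is made. Theorem A follows from a sharp statement in which $X$ need not be compact.

**Theorem B.** *Let $(X,V)$ be a directed manifold. Let $\gamma$ be a continuous function on $V$, positive off the zero section, with $\gamma(\lambda\xi)=|\lambda|^2\gamma(\xi)$. Assume that $\gamma(f'(0))\le1$ for every $V$-curve $f:\mathbb D\to X$.*

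*Let $K\subset X$ be compact and $0<c<1$. For every large $k$ there are a regular $k$-jet metric $H$ and $\varepsilon>0$ such that*
$$H(f)\ge c\,\gamma(f'),\qquad \Delta\log H(f)\ge 2H(f)+\varepsilon|f'_{[k]}|^2$$
*for every immersed $V$-curve $f$, at all points of $f^{-1}(K)$.*

The last norm is taken in any Hermitian metric on $X_k(V)$. When $K=X$, the Ahlfors–Schwarz lemma turns these inequalities back into $c\gamma(f'(0))\le1$. So the constants are optimal.

**Corollary C.**

1. *Let $X$ be a complete subvariety of a smooth complex variety, for instance any projective variety. Then $X$ is Borel hyperbolic if and only if some analytic neighbourhood of $X$ carries a regular jet metric with $\Delta\log H\ge2H$.*
2. *A complex manifold $X$ is Kobayashi hyperbolic if and only if it has a Hermitian metric $\gamma$ such that each relatively compact open subset carries a regular jet metric with $H\ge\gamma$ and $\Delta\log H\ge2H$. If $X$ is open in a compact complex space $Y$, it is hyperbolically embedded if and only if $\gamma$ can be taken to come from $Y$.*
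3. *The Kobayashi–Royden metric of a compact hyperbolic manifold is given, for $\xi\ne0$, by*
$$\mathbf k_X(\xi)^2=\sup_H\ \inf_{f'(0)=\xi}H(f)(0).$$
*Here $f$ runs over germs of curves and $H$ over regular jet metrics with $\Delta\log H\ge2H$.*
4. *A compact hyperbolic Kähler manifold has positive hyperbolic index $\mathrm{hyp}^{(\infty)}$ in the sense of Dinh–Nguyen–Vu. This is one direction of the equivalence they conjecture in [DNV].*

The order $k$ is not effective, and for noncompact $X$ it depends on $K$.

### Previous work

That negative curvature implies hyperbolicity is due to Ahlfors [Ah] and Grauert–Reckziegel [GR], and for jets to Green–Griffiths [GG] and Demailly [De, Theorem 7.8]. Demailly showed that no fixed $k$ works for all hyperbolic surfaces [De, §8]. Broder and Gaussier [BG] give further hyperbolic surfaces without negatively curved Hermitian metrics.

To my knowledge, the converse was known only in special cases. For $V$ of rank one it follows from Candel's uniformization theorem [Ca]. It also holds when there are enough global jet differentials vanishing on an ample divisor [De, §7]. That method cannot reach all hyperbolic manifolds [DR].

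The recent proofs that hyperbolic manifolds have ample canonical bundle [OAI, QT] concern Ricci curvature and are not used here.

### Method

If Theorem B fails, convex duality produces measures on the space of infinite formal jets (§3). To each jet metric they assign a *flux*, which measures its size near the singular jets. We prove two estimates.

- Wronskian metrics attain the largest possible flux in the limit (§4). This reduces to a lemma on valued differential fields.
- Almost every formal jet converges, and the Poincaré metrics of the resulting curves satisfy a Gauss–Bonnet inequality involving that same flux (§5).

Together they contradict the dual inequality.

The duality follows an idea of Sullivan [Su], and §5 is modelled on the theory of laminations [Ca]. Wronskians of jets are used as in [Br], and the valuations are of the kind studied by Rosenlicht [Ro]. Euler characteristics of currents on the Semple tower are studied in [DNV].

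## 2. Jet calculus

Fix the data of Theorem B. Replacing $X$ by $X\times\mathbb C$, with $V$ tangent to the first factor, we may assume $n=\dim X\ge2$. Let $X_k$ denote the tower of $(X,T_X)$. It contains $X_k(V)$ as a closed submanifold. We construct metrics on $X_k$ and restrict them.

Let $\bar J=\varprojlim X_k(V)|_K$, a compact metrizable space. Let $J\subset\bar J$ be the dense subset of regular infinite jets.

**Convention.** Inequalities between functions of jets are asserted on $J$. The letters $a$ and $C$ denote positive constants that may change from line to line.

Choose Hermitian metrics on the $X_k$ and put $g_k=|f'_{[k]}|^2$. We arrange that $g_0\le g_1\le\cdots$ and that $g:=g_0\le\gamma$ on $V$. A *jet function* is a smooth real function on some $X_k^{\rm reg}$. An example is
$$h_k=\log(g_k/g)\ge0,$$
which tends to $+\infty$ along $X_{k+1}\setminus X_{k+1}^{\rm reg}$.

Differentiating along immersed curves, set
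$$Lu=\frac{\Delta u}{g},\qquad \Gamma(u,w)=\frac{\operatorname{Re}(\partial u\,\overline{\partial w})}{g},\qquad \Gamma(u)=\Gamma(u,u),\qquad \kappa=\frac{\Delta\log g}{g}.$$
These do not depend on the parametrization, so they are jet functions. The chain rule reads
$$L\Psi(u_1,\dots,u_q)=\sum\Psi_i\,Lu_i+\sum\Psi_{il}\,\Gamma(u_i,u_l).\tag{1}$$

We write $M$ for a regularized maximum. It is smooth, convex and nondecreasing, commutes with adding a constant to all arguments, and satisfies $\max\le M\le\max+1$. Its partial derivative vanishes at any argument that is at least $2$ below the maximum. The other arguments are called *active*. If only one is active, $M$ equals it.

Let $\mathcal D=\bigcup_kC^\infty(X_k,\mathbb R)$. Its image in $C(\bar J)$ is dense. For $\psi\in C^\infty(X_k)$ we have $|L\psi|+\Gamma(\psi)\le Ce^{h_k}$.

The metric $g_k$ is smooth on $\mathcal O_{X_{k+1}}(-1)$ and negatively curved on the fibres of $X_{k+1}\to X_k$. Hence
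$$ae^{h_{k+1}}-Ce^{h_k}\le\kappa+Lh_k\le Ce^{h_{k+1}}.\tag{2}$$
Take rapidly decreasing positive weights $\lambda_0,\dots,\lambda_{k-1}$ with sum $1$, and put $n_k=\sum_{i<k}\lambda_ih_i$. Since $h_0=0$, we get
$$\kappa+Ln_k\ge ae^{h_k}-C,\qquad ah_{k-1}\le n_k\le(1-\lambda_0)h_{k-1}.\tag{3}$$

Let $\mathcal P$ be the convex set of jet functions $u$ such that $e^ug$ is a regular jet metric and both $u$ and $\kappa+Lu$ are bounded below. It contains every $n_k$. If $e^ug$ is a $k$-jet metric, then it is also a $(k+1)$-jet metric, and $u\le h_{k-1}+C$.

### Invariants

An *invariant* of order $k$ and weight $m$ is a local expression $P(f)$, polynomial in $f',\dots,f^{(k)}$ with holomorphic coefficients, such that $P(f\circ\phi)=\phi'^m\,P(f)\circ\phi$. We use two constructions.

- In coordinates, $(x_1')^{2i-1}d^ix_b/dx_1^i$ is an invariant of weight $2i-1$.
- The Wronskian of $N$ invariants of weight $m$ is an invariant of weight $Nm+N(N-1)/2$.

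Invariants are the local sections of a vector bundle $E_{k,m}$. By the direct image formula [De, Theorem 6.8], $P(f)$ is the value on $(f'_{[k-1]})^{\otimes m}$ of a holomorphic section of $\mathcal O_{X_k}(m)$. In particular, locally on $X$,
$$|P(f)|^2\le Cg_{k-1}^m.\tag{4}$$

Thus evaluation is a holomorphic map $\mathrm{ev}_{k,m}$ from $\mathcal O_{X_k}(-m)$ to the pullback of $E_{k,m}^*$, and it is nonzero on regular jets. Give $E_{k,m}$ a Hermitian metric. Its curvature is bounded over $K$, so $\Delta\log|\mathrm{ev}_{k,m}|^2\ge-Cg$. By (1),
$$w_N=\log\Big(1+\frac1g\sum_{1\le k,m\le N}|\mathrm{ev}_{k,m}|^{2/m}\Big)\in\mathcal P.\tag{5}$$

## 3. Duality

Put
$$S(u)=\kappa+Lu-2ce^u,\qquad \ell=\log(c\gamma/g).$$
Call $u\in\mathcal P$ *admissible* if $S(u)$ is bounded below. Since $S$ is concave, the admissible functions form a convex set.

Let $u\in\mathcal P$, let $0<\theta\le1$, and let $k$ be large. By (3), the function $u_\theta=(1-\theta)u+\theta n_k$ satisfies $e^{u_\theta}\le Ce^{(1-\theta\lambda_0)h_k}$. Therefore
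$$S(u_\theta)\ge ae^{h_k}-C,\qquad u_\theta\ge ah_{k-1}-C.\tag{6}$$
In particular $u_\theta$ and $n_k$ are admissible.

Suppose some admissible $u$ has $\inf S(u)>0$ and $\inf(u-\ell)>0$. For small $\theta$, concavity gives $S(u_\theta)\ge\varepsilon e^{h_k}$ and $u_\theta\ge\ell$. Then $H=ce^{u_\theta}g$ proves Theorem B with $c^2$ in place of $c$, which suffices.

**From now on we assume that no such $u$ exists.** We reach a contradiction in §6.

**Lemma 1.** *There are positive measures $\mu,\nu$ on $J$, of combined mass $1$, such that*
$$\int S(u)\,d\mu+\int(u-\ell)\,d\nu\le0\tag{7}$$
*for all admissible $u$. There is a finite positive measure $\sigma$ on $J$ such that, with $\tau=\sigma-\nu$,*
$$\int L\psi\,d\mu=\int\psi\,d\tau\qquad(\psi\in\mathcal D).\tag{8}$$
*For all $k$ we have $e^{h_k}\in L^1(\mu)$ and $h_k\in L^1(\sigma+\nu)$.*

*Proof.* Let $T_u$ be the function on $J\sqcup J$ equal to $S(u)$ on the first copy and to $u-\ell$ on the second. It is bounded below and concave in $u$, and $\inf T_u\le0$.

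Given admissible $u_1,\dots,u_q$ and $\varepsilon>0$, some finitely supported probability measure gives every $T_{u_i}$ integral less than $\varepsilon$. Otherwise, separation in $\mathbb R^q$ would give a convex combination $u$ of the $u_i$ with $T_u\ge\varepsilon$.

Extend each $T_u$ to $\bar J\sqcup\bar J$ by its lower semicontinuous envelope. Compactness of the space of probability measures now gives $\mu,\nu$ on $\bar J$ satisfying (7). Taking $u=n_k$ and using (6) shows that they are carried by $J$ and have the stated integrability.

Let $\psi\in C^\infty(X_k)$ with $k\ge1$. Let $w$ be admissible with $w\ge ah_k-C$, as provided by (6). For $A\ge0$ put
$$U_A=M(\psi,w-A).\tag{9}$$
Where $\psi$ is active, $h_k\le C_A$ and $U_A\le\psi+3$. Elsewhere $U_A=w-A$. By (1), $U_A$ is admissible, and $S(U_A)\ge-Ce^{h_k}$ uniformly in $A$. Also $U_A\ge\psi$, with equality near any given regular jet once $A$ is large. Fatou's lemma and (7) give
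$$\int L\psi\,d\mu+\int\psi\,d\nu\le2\int e^\psi d\mu+C,$$
with $C$ independent of $\psi$.

Apply this to large multiples of a function $\psi\le0$. It shows that the left side is a positive linear functional on $\mathcal D$. This functional is given by a measure $\sigma$ on $\bar J$, which proves (8).

The inequality $\int\psi\,d\sigma\le2\int e^\psi d\mu+C$ extends to bounded Borel functions by approximation, and to nonnegative ones by monotone convergence. So $\sigma$ is carried by $J$ and integrates $h_k$. ∎

The letter $G$ will denote nonnegative $\mu$-integrable functions. Call a jet function $u$ *moderate* if $|u|\le C(1+h_k)$ for some $k$, and *tame* if in addition $Lu\in L^1(\mu)$. The $h_k$ are tame by (2). The *flux* of a tame function is
$$\Phi(u)=\int Lu\,d\mu-\int u\,d\tau.$$

**Lemma 2.**

1. *A moderate $u$ with $Lu\ge-G$ is tame. If it is also bounded above, then $\Phi(u)\le0$. Hence $\Phi$ is monotone and vanishes on bounded tame functions.*
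2. *A smooth convex function with bounded gradient, applied to tame functions, gives a tame function. The Hessian term in (1) is then integrable.*
3. *Let $U\subset X$ be open and $\chi\in C_c^\infty(U)$. Let $u$ be a jet function over $U$ that is moderate and satisfies $Lu\ge-G$ over $\operatorname{supp}\chi$. Then $\chi^2u$ is tame.*

*Proof.* (1) Suppose first that $u\le C$, and take $k$ large. The function $M(u-\varepsilon h_k,-A)$ equals $-A$ near the jets of $J$ where $h_k$ is large. So it agrees near $J$ with an element of $\mathcal D$. By (1) and (8),
$$\int\vartheta_A\,L(u-\varepsilon h_k)\,d\mu\le\int M(u-\varepsilon h_k,-A)\,d\tau,$$
where $0\le\vartheta_A\le1$ and $\vartheta_A\to1$ as $A\to\infty$. Apply Fatou's lemma, then let $\varepsilon\to0$. For general $u$, apply this case to $u-Ch_k$.

(2) This follows from part 1 and the chain rule.

(3) Write $u$ as the difference of $u-C(1+h_k)$ and $-C(1+h_k)$. This reduces us to the case $u\le-1$. Put $\Psi(u)=u-\sqrt{-u}$, so that $1\le\Psi'\le\frac32$ and $\Psi''=\frac14|u|^{-3/2}$. Since $L\chi$ and $\Gamma(\chi)$ are bounded, absorbing the cross term gives
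$$L(\chi^2\Psi(u))\ge\chi^2\Psi'Lu+\tfrac18\chi^2|u|^{-3/2}\Gamma(u)-C|u|^{3/2}$$
over $\operatorname{supp}\chi$. The last term is integrable. By part 1, so are $\chi^2Lu$ and $\chi^2|u|^{-3/2}\Gamma(u)$. Hence $|\chi|\Gamma(u)^{1/2}$ is integrable, and then so is $L(\chi^2u)$. ∎

Every $u\in\mathcal P$ is tame. In (9) the difference $U_A-w$ is bounded, so $\Phi(U_A)=\Phi(w)$. Use this to rewrite (7) for $U_A$, taking $w=u_\theta$. Let $A\to\infty$, by dominated convergence, and then $\theta\to0$. We obtain
$$\int\kappa\,d\mu+\Phi(u)+\int\psi\,d\sigma\le2c\int e^\psi d\mu+\int\ell\,d\nu\qquad(u\in\mathcal P).\tag{10}$$
This holds for $\psi\in\mathcal D$, hence for every Borel function $\psi$ that is bounded below.

## 4. Wronskians attain the maximal flux

The numbers $\Phi(h_j)$ increase with $j$. Let $\Phi_\infty$ be their limit. The $h_j$ need not lie in $\mathcal P$, so (10) does not apply to them directly.

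**Proposition 3.** *We have $\sup_N\Phi(w_N)\ge\Phi_\infty$. Consequently $\Phi_\infty$ is finite, and (10) holds with $\Phi_\infty$ in place of $\Phi(u)$.*

### An algebraic lemma

Call an invariant *rational* if it is a polynomial over $\mathbb Q$ in the coordinates and their derivatives. It can be evaluated on a tuple $x$ in any differential field $(F,D)$ of characteristic zero. Replacing $D$ by $uD$ multiplies the value by $u^m$, because this is a polynomial identity that holds for holomorphic germs.

**Lemma 4.** *Let $(F,D)$ be a differential field of characteristic zero, with a nontrivial real valuation $v$ such that*
$$v(Dy)\ge v(y)\ \text{ for all }y,\quad\text{with equality if }v(y)\ne0.\tag{11}$$
*Let $x_1,\dots,x_n\in F$ satisfy $v(x_b)\ge0$ and $Dx_1\ne0$. Assume that the elements $(D/Dx_1)^ix_b$, $i\ge0$, generate $F$ over $\mathbb Q$. Put*
$$s=\inf v(P(x))/m,$$
*where $P$ runs over the rational invariants of all weights $m\ge1$. Then $s\le v(D\xi)$ whenever $v(\xi)\ge0$.*

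*Proof.* By (11), $v$ is trivial on $\mathbb Q$ and $v(P(x))\ge0$. By the generation hypothesis, each element of $F$ is a quotient of values of two rational invariants of equal weight.

Call nonzero elements $y_1,\dots,y_N$ a *good family* if their Wronskian satisfies $v(W)=\sum v(y_i)$. Multiplying by a common nonzero factor preserves this property. Elements with distinct valuations form a good family. This follows by induction from (11) and
$$W(y_1,\dots,y_N)=y_1^N\,W\big(D(y_2/y_1),\dots,D(y_N/y_1)\big).$$
If the Wronskian of a good family is also the Wronskian of the values of $N\ge2$ rational invariants of equal weight, then
$$s\le\frac{2\sum v(y_i)}{N(N-1)}.\tag{12}$$

Fix $\varpi\neq0$ with $v(\varpi)>0$, taking a uniformizer if $v$ is discrete. Multiplying $D$ by a unit, we may assume $D\varpi=\varpi$. Write $\varpi=P/Q$, where $P,Q$ are values of invariants of equal weight. The derivation $D$ induces a derivation of the residue field $\bar F$.

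*Case 1: the value group is dense.* For each $l$ choose $\eta$ with $0<v(\eta)<v(\varpi)/l$. For every $d$, the family
$$\varpi^i\eta^q\qquad(0\le i<d,\ 0\le q<l)\tag{13}$$
has distinct valuations, so it is good.

Write $\eta=P_1/Q_1$ in the same way and multiply (13) by $Q^dQ_1^l$. We get values of invariants of equal weight. Their valuations are at most $Cd+C_l$, with $C$ independent of $l$. Letting $d\to\infty$ in (12) gives $s\le2C/l$. Hence $s=0$.

*Case 2: $v$ is discrete and $D\ne0$ on $\bar F$.* Choose a unit $\eta$ with nonconstant residue $\bar\eta$. We show that (13) is again good. Then $s=0$ as in Case 1.

Extend $D$ to $\bar F(T)$ by $DT=T$. By (11), applied to a lift of $y$ times $\varpi^i$, we have $Dy+iy\ne0$ for $y\in\bar F^\times$ and $i\in\mathbb Z\setminus\{0\}$.

It follows that $\bar F(T)$ has no new constants. Indeed, let $A/B$ be constant, with $A,B\in\bar F[T]$ coprime and $B$ monic of degree $b$. Then $B$ divides $DB$, so $DB=bB$ and $DA=bA$. Comparing coefficients shows that $A$ and $B$ are scalar multiples of $T^b$.

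The element $\bar\eta$ is transcendental over the constants. So the $T^i\bar\eta^q$ are linearly independent over the constants, and their Wronskian is nonzero. After dividing each column by its power of $T$, this Wronskian is the residue of the Wronskian of (13) with each column divided by its power of $\varpi$. Thus (13) is good.

*Case 3: $v$ is discrete and $D=0$ on $\bar F$.* Now $v(D\xi)\ge v(\varpi)$, so it suffices to prove $s\le v(\varpi)$.

Pass to the completion, with maximal ideal $\mathfrak m$. On $\mathfrak m^i/\mathfrak m^{i+1}$ the derivation acts as multiplication by $i$. By successive approximation, there is $\hat x\in\mathfrak m$ with $D\hat x=Dx_1$. Write $v(\hat x)=l\,v(\varpi)$. The family
$$\hat x^{\,i}P^qQ^{l-q}\qquad(0\le i<d,\ 0\le q<l)$$
has the distinct valuations $lv(Q)+(li+q)v(\varpi)$. Since $x_1-\hat x$ is a constant, its Wronskian is that of the invariants $x_1^iP^qQ^{l-q}$. Letting $d\to\infty$ in (12) gives $s\le v(\varpi)$. ∎

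### Proof of Proposition 3

Fix $j$ and put
$$r=1+h_j,\qquad u_N=\log(1+e^{h_j-w_N}).$$
The $u_N$ are tame and decrease with $N$. They satisfy $0\le u_N\le r$ and $h_j\le w_N+u_N$. It suffices to show that $\Phi(u_N)\to0$. Suppose instead that $\Phi(u_N)\ge\delta>0$ for all $N$. We construct a field that violates Lemma 4.

**Step 1: a formula for the flux.** Lemma 2(2), applied to $\sqrt{u^2+r^2}$, shows that for every tame $u$,
$$G_u=\frac{|r\,\partial u-u\,\partial r|^2}{g\,(u^2+r^2)^{3/2}}\in L^1(\mu).\tag{14}$$
The function $\sqrt{\lambda^2+r^2}-\lambda$ lies between $0$ and $r$ and has flux $\Phi(r)$. So (1) gives
$$\lambda^2\int_{r\ge\lambda}r^{-3}\,\Gamma(r)\,d\mu\le C\qquad(\lambda\ge1).\tag{15}$$

Fix a smooth concave function $\phi$ with $\phi(y)=y$ for $y\le1$ and $\phi$ constant for $y\ge2$. Define positive measures
$$m_\lambda=-\lambda^{-1}\phi''(r/\lambda)\,\Gamma(r)\,\mu,$$
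carried by $\{\lambda\le r\le2\lambda\}$. We claim that for tame $u$ with $0\le u\le Cr$,
$$\lim_{\lambda\to\infty}\int\frac ur\,dm_\lambda=\Phi(u).\tag{16}$$

Put $\chi(r)=\lambda\phi(r/\lambda)/r$ and $q=u/r$. Then
$$L(\chi u)=\chi Lu+u\chi'Lr+2\chi'\big(\Gamma(u,r)-q\Gamma(r)\big)+q\lambda^{-1}\phi''(r/\lambda)\Gamma(r).$$
We have $0\le\chi\le1$, $\chi=1$ for $r\le\lambda$, and $|\chi'|\le C\lambda/r^2$. The integral of the second term tends to $0$ by dominated convergence. The integral of the third tends to $0$ by Cauchy–Schwarz, (14) and (15). Since $\chi u$ is bounded and tame, its flux is zero. This proves (16).

**Step 2: choosing a sequence of jets.** By (16), the mass of $m_\lambda$ tends to $\Phi(r)$. With $\delta'=\delta/(2\Phi(r))$, it follows that
$$\liminf_\lambda m_\lambda\{u_N\ge\delta'r\}\ge\delta/2.$$
Next apply (16) to $\log2-\log(e^{-h_k}+e^{-Ar})$, whose flux is at most $\Phi(h_k)$. This gives
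$$\limsup_\lambda m_\lambda\{h_k\ge Ar\}\le\Phi(h_k)/A.$$
Finally, for every integrable $G\ge0$,
$$\int\frac{rG}{\Gamma(r)}\,dm_\lambda\le C\int_{r\ge\lambda}G\,d\mu\longrightarrow0.$$

Choose $A_k$ with $\sum\Phi(h_k)/A_k<\delta/4$. Given a countable family $\mathcal G$ of such $G$, these three facts provide jets $y_i\in J$ with $r(y_i)\to\infty$ and
$$u_N\ge\delta'r,\qquad h_k\le A_kr,\qquad \frac{rG}{\Gamma(r)}\to0\quad(G\in\mathcal G)\tag{17}$$
along the sequence. The first two conditions hold for each $N$ and $k$ once $i$ is large.

To specify $\mathcal G$, cover $K$ by finitely many charts with cutoffs $\chi$, such that the interiors of the sets $\{\chi=1\}$ cover $K$. For a rational invariant $P$ of weight $m$ in a chart and an integer $N\ge1$, the function
$$u=\chi^2\log\big(|P|^2g^{-m}+e^{-Nr}\big)\tag{18}$$
is tame by Lemma 2(3). Indeed, the logarithm is moderate by (4), and its image under $L$ is at least $-m|\kappa|-N|Lr|$.

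Let $\mathcal G$ consist of $1$, $e^{h_1}$ and the $G_u$ for all these $u$. Each such $u$ is $O(r)$ along the sequence. So (17) gives
$$\Gamma(r)\to\infty,\qquad e^{h_1}=o(\Gamma(r)),\qquad \frac{\partial u}{\partial r}-\frac ur\to0.\tag{19}$$

**Step 3: a valuation.** Pass to a subsequence converging in $\bar J$. Work in a chart where $\chi=1$ near the limiting base point. Order the coordinates so that $|x_1'|^2\asymp g$ along the sequence.

Let $R$ be the polynomial ring over $\mathbb Q$ in $x_1$ and the $d^ix_b/dx_1^i$, for $b\ge2$ and $i\ge0$. It carries the derivation $d_1=d/dx_1$. Every $A\in R$ has the form $P/(x_1')^m$ with $P$ a rational invariant. After a diagonal extraction,
$$v(A)=-\lim_i\frac{\log|A(y_i)|^2}{r(y_i)}$$
exists for all $A\in R$. It is never $-\infty$, by (4) and (17).

Since $r(y_i)\to\infty$, we have $v(AB)=v(A)+v(B)$ and $v(A+B)\ge\min(v(A),v(B))$. So $\mathfrak p=\{v=\infty\}$ is a prime ideal. Both $v$ and $d_1$ extend to $R_{\mathfrak p}$, and $v$ induces a valuation on the residue field $F$ of $R_{\mathfrak p}$.

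We claim that for every unit $A$ of $R_{\mathfrak p}$,
$$\frac{\partial A}{A\,\partial r}\longrightarrow-v(A).\tag{20}$$
It suffices to treat $A=P/(x_1')^m\in R\setminus\mathfrak p$. Take $N>v(A)$ in (18), and put $\eta=|x_1'|^2/g$. Then $u/r\to-v(A)$, and
$$\partial u=\vartheta\,(\partial A/A+m\,\partial\log\eta)-(1-\vartheta)N\,\partial r,\qquad\text{with }\vartheta\to1.$$
The function $\log\eta$ is smooth near the limit point in $X_1$, so $\Gamma(\log\eta)\le Ce^{h_1}$. Now (20) follows from (19).

Next we find finite sets $\Xi_k\subset R_{\mathfrak p}$ of functions that are holomorphic near the limit point in $X_k$ and include a coordinate system there. Start with $\Xi_0=\{x_b\}$. Given $\Xi_k$, choose $\xi_k\in\Xi_k$ whose differential is nonzero on the limiting line in $X_{k+1}$. Then $|d_1\xi_k|^2\asymp e^{h_k}\ge1$ along the sequence, so $d_1\xi_k$ is a unit. Put
$$\Xi_{k+1}=\Xi_k\cup\{d_1\zeta/d_1\xi_k:\zeta\in\Xi_k\}.$$

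Let $\xi=\xi_j$ and $\varpi=1/d_1\xi$. Then $v(\xi)\ge0$, $|\partial\xi|^2\asymp g_j$ and $v(\varpi)=1$.

By (19) and (20), $d_1\varpi$ is a unit. Put $D=(\varpi/d_1\varpi)\,d_1$. For a unit $A$, (20) says that $DA/A\to v(A)$ along the sequence. This gives (11) for units. If $v(A)=\infty$, apply that result to $A+\varpi^N$ and $\varpi^N$ to get $v(DA)\ge N$ for every $N$. Hence $D$ descends to $F$, and all hypotheses of Lemma 4 hold.

**Step 4: the contradiction.** Let $P$ be a rational invariant of weight $m$. For large $N$, (5) and (17) give
$$|P|^{2/m}\le Cge^{w_N}\le C'g_je^{-\delta'r}$$
along the sequence. The element $P/(\partial\xi)^m$ of $R_{\mathfrak p}$ therefore has valuation at least $m\delta'$. Its image in $F$ is $P(x)/(D\xi)^m$. So $s\ge v(D\xi)+\delta'$, with $v(D\xi)$ finite. This contradicts Lemma 4. ∎

## 5. A Gauss–Bonnet inequality for formal jets

### The Poincaré metric of a germ

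Consider the set of irreducible germs of analytic curves in $X$ tangent to $V$, singular germs included. Local normalizations give it complex charts, and it is Hausdorff by the identity theorem. Its components are Riemann surfaces, which we call *leaves*. Every nonconstant $V$-curve lifts to a leaf.

By the hypothesis of Theorem B, every leaf is hyperbolic and its Poincaré metric $\Pi$ satisfies $\Pi\ge\gamma$. On convergent regular infinite jets tangent to $V$, put $p=\log(\Pi/g)$. This function is smooth along leaves, and
$$p\ge0,\qquad p\ge\ell-\log c,\qquad Lp=2e^p-\kappa.\tag{21}$$

The function $p$ is Borel. Indeed, $e^{-p(y)/2}$ is the supremum of $|f'(0)|$ over $V$-discs with infinite jet $y$ at $0$. The $V$-discs with image in a given compact set and $|f'(0)|\ge a$ form a compact family, by Ascoli's theorem. So the sets $\{p<A\}$ are $\sigma$-compact.

### A barrier that detects convergence

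The next estimate is useful because its constant does not depend on $k$.

**Lemma 5.** *Let $x(z)$ be a holomorphic germ in $\mathbb C^N$ whose first coordinate is $z$. Put $\mathbf a_i=x^{(i)}(z)/i!$, and define $s=s_k(z)\ge0$ by*
$$\sum_{i=1}^k|\mathbf a_i|^2e^{-is}=1.$$
*Wherever $e^s\ge2|\mathbf a_1|^2$, we have*
$$\Delta_z\log(1+e^{s/2})\ge(1+e^{s/2})/512.$$

*Proof.* The function $s$ is smooth by the implicit function theorem. Put
$$\mathbf v_i=\mathbf a_ie^{-is/2},\qquad \zeta=e^{-s/2}\partial_zs,\qquad N_q=\sum_{i=1}^k i^q|\mathbf v_i|^2 .$$
Then $N_2\ge N_1\ge1$. Apply $\Delta_z$ to the defining equation and use $\mathbf a_i'=(i+1)\mathbf a_{i+1}$. This gives
$$N_1\,\Delta_zs=e^s\sum_{i=1}^k|(i+1)\mathbf v_{i+1}-\zeta\, i\,\mathbf v_i|^2.$$
In particular $\Delta_zs\ge0$.

The hypothesis says $|\mathbf v_1|^2\le\frac12$. So the vector $((i+1)\mathbf v_{i+1})_{i\le k}$ has squared norm at least $N_2-\frac12\ge N_2/4$. If $|\zeta|\le\frac14$, the triangle inequality gives $\Delta_zs\ge e^s/16$. Otherwise $|\partial_zs|^2\ge e^s/16$.

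For $s\ge0$, the first and second derivatives of $\log(1+e^{s/2})$ are both at least $e^{-s/2}/16$. So in either case $\Delta_z\log(1+e^{s/2})\ge e^{s/2}/256$. ∎

**Lemma 6.** *For each $j\ge0$ there are jet functions $b_{j,k}$, increasing with $k\ge1$, such that*
$$h_j\le b_{j,k}\le h_{j+k}+C_k,\qquad \kappa+Lb_{j,k}\ge ae^{b_{j,k}}-Ce^{h_{j+1}},\tag{22}$$
*with $a,C$ independent of $k$. Put $b_j=\sup_kb_{j,k}$. Every jet of $J$ with $b_j<\infty$ converges, and satisfies*
$$p\le2b_j-h_j+C.\tag{23}$$

*Proof.* Cover the part of $X_{j+1}$ over $K$ by finitely many open sets $W_\alpha$. We require each to lie over a chart of $X_j$ whose first coordinate $z$ has $dz\ne0$ on the tautological line. Choose $\chi_\alpha\in C_c^\infty(W_\alpha)$, with values in $[0,1]$, such that the interiors of the sets $\{\chi_\alpha=1\}$ still cover.

Apply Lemma 5 to $f_{[j]}$, parametrized by $z$, and put $\beta_{\alpha,k}=(1+e^{s_k/2})|z'|^2$. Where $\chi_\alpha>0$ we have
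$$|z'|^2\asymp g_j,\qquad |\mathbf a_1|\le C,\qquad \Delta\log\chi_\alpha^2\ge-Cg_{j+1}/\chi_\alpha^2.$$
For a large constant $A$, define $\beta_k=e^{b_{j,k}}g$ by
$$\log\beta_k=M\Big(\log(Ag_{j+1}),\ \big(\log(\chi_\alpha^2\beta_{\alpha,k})\big)_\alpha\Big).$$
This is smooth on regular jets, because the term of index $\alpha$ is inactive near the zeros of $\chi_\alpha$. It increases with $k$, and $\beta_k\ge g_j$.

If the term of index $\alpha$ is active, then $\chi_\alpha^2\beta_{\alpha,k}\ge e^{-3}\beta_k\ge e^{-3}Ag_{j+1}$. For $A$ large, independently of $k$, this implies the hypothesis of Lemma 5. It also gives
$$\Delta\log(\chi_\alpha^2\beta_{\alpha,k})\ge\Big(\frac1{512}-\frac CA\Big)\beta_{\alpha,k}\ge a\beta_k.$$
If the first term is active, then $\beta_k\le Cg_{j+1}$, and (2) gives $\Delta\log g_{j+1}\ge a\beta_k-Cg_{j+1}$. Convexity of $M$ now yields the differential inequality in (22).

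The components of $\mathbf a_i(z')^{2i-1}$ are invariants of $f_{[j]}$. By (4), applied to the directed manifold $(X_j,V_j)$,
$$|\mathbf a_i|\le C_k\big(g_{j+k}/|z'|^2\big)^{i}\qquad(i\le k).$$
Also $e^{s_k/2}\le C_k\max_{i\le k}|\mathbf a_i|^{1/i}$. Hence $\beta_k\le C_kg_{j+k}$.

Finally, suppose $b_j(y)<\infty$, and choose $\alpha$ with $\chi_\alpha(y)=1$. Then $s=\sup s_k$ is finite, and $|\mathbf a_i|\le e^{is/2}$ for all $i$. The Taylor series of $f_{[j]}$ therefore converges on a disc of radius $ae^{-s/2}$ and stays in a fixed compact subset of the chart. Its projection to $X$ represents $y$, and is tangent to $V$ by the identity theorem. The Schwarz lemma gives
$$\Pi\le Ce^s|z'|^2\le C(ge^{b_j})^2/g_j,$$
which is (23). ∎

By (22), $b=b_{j,k}$ is tame and $\Phi(b)\le\Phi_\infty$. Integrating (22), and applying (10) to $\psi=b-A$, we get
$$a\int e^b d\mu+\int b\,d\nu\le C+\int b\,d\sigma,\qquad \int b\,d\sigma\le2e^{-A}\int e^bd\mu+C_A.$$
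For large $A$, these bound all three integrals uniformly in $k$. By monotone convergence,
$$b_j\in L^1(\mu+\nu+\sigma).\tag{24}$$
So almost every jet converges, and $p\in L^1(\mu+\nu+\sigma)$.

### Approximation by functions of finite jets

**Lemma 7.** *Let $Z\subset J$ be a Borel set on which $b_0$ is bounded and $p\le\Lambda$, with $\Lambda\ge0$. Let $m$ be a finite measure on $Z$. There are $\psi_i\in\mathcal D$, with $\psi_i\le\Lambda+1$, such that $\psi_i\to p$ and $L\psi_i\to Lp$ in $L^1(m)$.*

*Proof.* Use the charts of Lemma 6 with $j=0$. Take a partition of unity near $X_1|_K$ subordinate to the interiors of the sets $\{\chi_\alpha=1\}$. On $Z$, each Taylor coefficient is bounded. So the partition has bounded leafwise derivatives, and $Z$ has relatively compact image in every $X_k^{\rm reg}$.

It therefore suffices to work in one chart. There we approximate $p$ and its leafwise derivatives of order at most two, in $L^1(m)$, by jet functions with values in $[0,\Lambda+1]$. Patching and a final cutoff then produce elements of $\mathcal D$.

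The germs $y$ in question are graphs over discs of a fixed radius $3\rho$, with values in a fixed compact subset of the chart. Let $T_wy$ be the germ obtained by moving the base point from $z$ to $z+w$. For $|w|\le2\rho$, the function $\log(\Pi/|dz|^2)$ is uniformly bounded and solves $\Delta u=2e^u$. Interior elliptic estimates bound $w\mapsto p(T_wy)$ in $C^3(|w|\le\rho)$, uniformly in $y$.

For a nonnegative mollifier $\phi$ supported in $|w|<\delta$, put
$$(q*\phi)(y)=\int q(T_wy)\,\phi(w)\,dw.$$
We approximate in three steps.

First, $p*\phi$ is within $O(\delta)$ of $p$ in the leafwise $C^2$ norm. Fix $\delta<\rho$ small. Then also $p(T_wy)\le\Lambda+1$ for $|w|<\delta$.

Second, push forward the product of $m$ and area measure on $|w|<\delta$ by $(y,w)\mapsto T_wy$. Smooth functions of finitely many Taylor coefficients are dense in $L^1$ of this measure. Choose such a function $q$ close to $p$, with $0\le q\le\Lambda+1$. Leafwise derivatives of a convolution fall on $\phi$. So $q*\phi$ is close to $p*\phi$ in $L^1(m)$, together with its leafwise derivatives of order at most two.

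Third, in the formula for $q*\phi$, replace $T_wy$ by the jet at $z+w$ of the degree $N$ Taylor polynomial of $y$. The result is a jet function with values in $[0,\Lambda+1]$. By Cauchy's estimates it converges to $q*\phi$ in the leafwise $C^2$ norm as $N\to\infty$, uniformly in $y$. ∎

### The inequality

**Proposition 8.** *We have*
$$2\int e^pd\mu-\int\kappa\,d\mu-\int p\,d\tau\le\Phi_\infty.$$

*Proof.* Fix $j$ and $\varepsilon>0$. Put
$$B_k=2b_{j,k}-h_j+2\varepsilon b_{0,k},\qquad B=\sup_kB_k.$$
By (22), (23) and (24), the following hold:

- $B_k\ge2\varepsilon b_{0,k}\ge0$, and $B\in L^1(\mu+\nu+\sigma)$.
- $LB_k\ge-G$, where $G=Ce^{h_{j+1}}$ does not depend on $k$.
- $(1+\varepsilon)p\le B+C_0$ for some $C_0\ge0$.
- $\Phi(B_k)\le\Phi^*:=(2+2\varepsilon)\Phi_\infty-\Phi(h_j)$.

Write the first partial derivative of $M(x,y)$ as $\vartheta(x-y)$. For $\psi\in\mathcal D$ and $A>0$, the tame function $M(\psi,B_k-A)$ differs from $B_k$ by a bounded function. So its flux is at most $\Phi^*$. Apply (1) and let $k\to\infty$, using dominated convergence. With $\vartheta=\vartheta(\psi-B+A)$, we obtain
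$$\int\big(\vartheta L\psi-(1-\vartheta)G\big)\,d\mu-\int M(\psi,B-A)\,d\tau\le\Phi^*.\tag{25}$$

Choose $\lambda$ so large that $\Lambda=(\lambda+C_0)/(1+\varepsilon)$ satisfies $\Lambda+1\le\lambda-A-2$. Apply Lemma 7 to $Z=\{B\le\lambda\}$ and the measure $\mu+\nu+\sigma$.

Off $Z$, both $\psi_i$ and $p$ are at most $B-A-2$ almost everywhere. So there the integrands in (25) are the same for $\psi_i$ as for $p$. On $Z$, the convergence in Lemma 7 lets us pass to the limit. Thus (25) holds for $\psi=p$.

Let $A\to\infty$. Then $\vartheta\to1$, and $M(p,B-A)\to p$ with integrable bound $p+B+1$. Since $Lp=2e^p-\kappa$, Fatou's lemma gives the asserted inequality with $\Phi^*$ on the right. Finally let $\varepsilon\to0$ and $j\to\infty$, so that $\Phi^*\to\Phi_\infty$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Proposition 3, with $\psi=p$ in (10), gives
$$\int\kappa\,d\mu+\Phi_\infty+\int p\,d\sigma\le2c\int e^pd\mu+\int\ell\,d\nu.$$
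All terms are finite, by (24) and Proposition 8. Add Proposition 8 and use $\tau=\sigma-\nu$:
$$2(1-c)\int e^pd\mu+\int(p-\ell)\,d\nu\le0.$$
By (21), $e^p\ge1$ and $p-\ell\ge-\log c>0$. Since $\mu+\nu$ has mass $1$, this is impossible. The assumption made in §3 is therefore false, and Theorem B follows. ∎

**Proof of Theorem A.** Nondegenerate negative jet curvature implies hyperbolicity by [De, Theorem 7.8].

Conversely, let $(X,V)$ be compact and hyperbolic. Brody's lemma bounds $|f'(0)|$ uniformly over $V$-discs. So Theorem B applies with $K=X$ and $\gamma$ a small Hermitian metric.

Over $X_k(V)^{\rm reg}$, the vectors $f'_{[k]}$ of immersed $V$-curves are dense in $V_k$. Hence the curvature of $H^{-1}$ is at least $\varepsilon|\cdot|^2$ along $V_k$ on that open set. The weights are quasi-plurisubharmonic, so the part of the curvature current carried by the complementary null set is positive. The inequality therefore holds on all of $X_k(V)$ in the sense of distributions. ∎

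**Proof of Corollary C.** We use the Ahlfors–Schwarz lemma [De, §§3, 7] in this form: if a regular jet metric satisfies $\Delta\log H\ge2H$, then $H(f)(0)\le1$ for every disc with $f'(0)\ne0$.

(1) By [JK, Theorem 1.2], $X$ is Borel hyperbolic exactly when it contains no nonconstant entire curve. In that case Brody's lemma, applied to shrinking neighbourhoods, gives a neighbourhood of $X$ in which $|f'(0)|$ is uniformly bounded over all discs. Apply Theorem B there, with $K$ a compact neighbourhood of $X$. The converse follows from the Ahlfors–Schwarz lemma.

(2) Hyperbolicity is equivalent to the existence of a Hermitian metric $\gamma$ on $X$ with $\gamma(f'(0))\le1$ for all discs [Roy]. Hyperbolic embedding is equivalent to the same condition with $\gamma$ coming from $Y$ [Ko, §3.3]. Theorem B gives the jet metrics, after rescaling $\gamma$. Conversely, apply the Ahlfors–Schwarz lemma to $f(\rho t)$ and let $\rho\to1$.

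(3) On a compact hyperbolic manifold, $\mathbf k_X$ is continuous and positive [Roy]. Theorem B with $\gamma=\mathbf k_X^2$ shows that the supremum is at least $\mathbf k_X(\xi)^2$. The Ahlfors–Schwarz lemma gives the opposite inequality.

(4) By [DNV, Theorem 1.2], nondegenerate negative jet curvature implies $\mathrm{hyp}^{(\infty)}(X,\omega)>0$ for every Kähler form $\omega$. Apply Theorem A. ∎
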